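\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{definition}[thm]{Definition}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\newtheorem{assumption}{Assumption}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\inter}{\operatorname{int}}
\newcommand{\dW}{\mathrm{d_W}}

\title{Singular Limits of Fast-Slow Maps with Chaotic Layer Dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the singular limit of planar fast-slow maps whose layer maps are unimodal, including the range in which periodic windows and chaos are interwoven. The maps are deterministic and fully coupled, and the results hold for almost every $C^\infty$ perturbation field in the sense of prevalence. There are two regimes. If all invariant measures near the attractor push the slow variable the same way, then it follows the equation obtained by averaging over physical measures, through the entire bifurcation diagram. If a chaotic attractor contains cycles which push in opposite directions, then the slow variable is pinned for almost $\eps^{-2}$ iterates, even when its averaged speed is not zero. For the quadratic family we obtain the singular limit of almost every orbit, with no condition on the sign of the drift. The main step is to exclude persistent returns to the critical point, by combining perturbations on two widely separated scales. As an application we describe the active phase of chaotic bursting for typical smooth perturbations of the Chialvo map.
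\end{abstract}

\noindent\textbf{Keywords:} fast-slow maps, averaging, unimodal maps, Collet--Eckmann condition, prevalence, bursting.

\noindent\textbf{MSC2020:} 37E05, 37D25, 37C20, 37C40, 34C29.

\section{Introduction}

The purpose of this article is to find the singular limit of a fast-slow map after its layer dynamics has become chaotic. We study planar maps
\begin{equation}\label{eq:map}
H_\eps:\quad
\begin{aligned}
x&\mapsto \bar x=f(x,w)+\eps h(x,w),\\
w&\mapsto \bar w=w+\eps g(x,w),
\end{aligned}
\end{equation}
with $0<\eps\ll1$, for which each layer map $f_w=f(\cdot,w)$ is unimodal. The basic example is the quadratic family $f_w(x)=w-x^2$. Maps of this kind describe the active phase of bursting in the neural models of Chialvo \cite{Chialvo} and Rulkov \cite{Rulkov}.

The discrete geometric singular perturbation theory of Jelbart and Kuehn \cite{JK1} describes \eqref{eq:map} near normally hyperbolic curves of fixed points, and their sequel \cite{JK2} covers folds and related singularities. The chaotic regime lies outside both. In \cite[Section 5.1]{JK1} the slow drift through the period-doubling cascade of the Chialvo map is observed numerically, and its analysis is left open. Two questions arise.
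\begin{itemize}
\item[(I)] \textit{Reduced problem}: What governs the slow variable when no critical manifold attracts the orbit?
\item[(II)] \textit{Validity}: Do typical orbits obey this law over the whole slow time-scale $n\sim\eps^{-1}$?
\end{itemize}
There is a natural candidate for (I). By theorems of Lyubich \cite{Lyu2}, Avila, Lyubich and de Melo \cite{ALM}, and Avila and Moreira \cite{AM1,AM2}, almost every map in a non-trivial analytic family has a unique physical measure $\mu_w$. This suggests the averaged equation
\begin{equation}\label{eq:avg}
\dot w=\bar g(w),\qquad \bar g(w)=\int g(x,w)\,d\mu_w(x).
\end{equation}
However, periodic windows are dense \cite{GS,Lyu1}, chaotic parameters have positive measure \cite{Jak}, and $w\mapsto\mu_w$ is in general discontinuous at the latter \cite{Thunberg}. Every passage through a chaotic parameter crosses infinitely many bifurcations.

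Averaging for fully coupled systems goes back to Anosov \cite{Anosov}, who assumed a smooth invariant measure. For dissipative chaotic systems it is well understood when the fast motion is uniformly hyperbolic; see Dolgopyat \cite{Dolg}, Kifer \cite{Kifer}, De Simoi and Liverani \cite{DL}, and the recent work \cite{DFF}. The closest results with critical points are those of Korepanov, Kosloff and Melbourne \cite{KKM} and of Dobbs and Korepanov \cite{DK}. There the quadratic map depends on $\eps$ but not on the slow variable, so that the orbit does not travel through the bifurcation diagram. Stochastic stability \cite{BV,Shen} concerns noise about one fixed map. We know of no published averaging theorem for \eqref{eq:map} across the chaotic range.

Some restriction on the field $G=(h,g)$ is necessary. If it is analytic, an orbit can follow a repelling cycle for a distance of order one past a flip \cite{Neishtadt,Baesens,FS}, and \eqref{eq:avg} fails. We therefore fix the layer maps and treat almost every $G\in C^\infty$, in the sense of prevalence \cite{HSY}. Once $G$ is chosen, nothing in the system is random. Our results are the following.
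\begin{itemize}
\item \textit{Transport.} Where all invariant measures near the attractor drift in one direction, the slow variable follows \eqref{eq:avg} and the fast variable is distributed according to $\mu_w$ (Theorem \ref{thm:A}).
\item \textit{Pinning.} Where a chaotic attractor contains cycles which drift in opposite directions, the slow variable does not move, whatever the value of $\bar g(w)$ (Theorem \ref{thm:B}).
\item \textit{Complete singular limit.} For the quadratic family, almost every orbit follows \eqref{eq:avg} until it meets the closure of the set of windows with opposing drift, and then stops (Theorem \ref{thm:C}).
\end{itemize}
That cycles can drive exceptional orbits away from the averaged motion is known \cite{BG,Kifer}. In the pinning regime they determine the motion of almost every orbit. We stress that the theorems make no assertion about a prescribed analytic field $G$.

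The main difficulty lies in the transport theorem. A typical smooth field acts on an orbit like a noise, but one which is smaller than every power of $\eps$. A return to within about $\eps$ of the critical point can erase this noise, and a sequence of such returns could in principle control the orbit indefinitely. To exclude this we use the critical orbit as a magnifying glass. It converts the tiny advance of $w$ between two returns into a much larger displacement in $x$. The orbit is thereby forced into new regions on a coarse scale, where the field has independent fluctuations of size $\eps^{o(1)}$, and these break the sequence. Among the tools, the binding argument is due to Benedicks and Carleson \cite{BC}, the distortion sum and the transversality condition to Tsujii \cite{Tsu1}, and the use of random smooth perturbations on many scales follows Kaloshin and Hunt \cite{KH} and Tsujii \cite{Tsu2}.

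Section \ref{sec:setting} introduces the layer map, the reduced problem and the notion of a typical field. The theorems are stated in Section \ref{sec:results} and proved in Section \ref{sec:proofs}. Section \ref{sec:apps} contains applications, and Section \ref{sec:outlook} lists what remains open.

\section{Fast-slow maps with unimodal layer dynamics}\label{sec:setting}

\subsection{The layer map}

Let $J$ be a compact interval. For $w\in J$ let $I_w$ be a compact interval which depends continuously on $w$ and has $0$ in its interior. Put $\mathcal U=\{(x,w):w\in J,\ x\in I_w\}$.

\begin{assumption}\label{ass:1}
\textup{(Unimodal layer maps)} The function $f$ is smooth near $\mathcal U$. For each $w\in J$, the map $f_w$ sends $I_w$ into its interior and has negative Schwarzian derivative. Its only critical point is $0$, and $f_w''(0)\ne0$. Every cycle with multiplier of modulus at most one attracts the critical point.
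\end{assumption}

By Singer's theorem the last condition only restricts the orbits of the endpoints of $I_w$. We write $z_n=(x_n,w_n)$ for an orbit of $H_\eps$ in $\mathcal U$, and stop it if $w_n$ leaves $J$.

\begin{definition}
\textup{(Regular and stochastic parameters)} A parameter $w$ is regular if $f_w$ has a hyperbolic attracting cycle. It is stochastic if there are $c,\lambda_0,\chi>0$ such that the critical orbit $c_k=f_w^k(0)$ satisfies
\begin{equation}\label{eq:CE}
|Df_w^k(c_1)|\ge ce^{\lambda_0k},\qquad |c_k|\ge ck^{-\chi}\qquad(k\ge1),
\end{equation}
and
\begin{equation}\label{eq:trans}
\Theta:=\sum_{k\ge0}\frac{\partial_wf(c_k,w)}{Df_w^k(c_1)}\ne0 .
\end{equation}
\end{definition}

\begin{assumption}\label{ass:2}
\textup{(Dichotomy)} Lebesgue almost every $w\in J$ is regular or stochastic.
\end{assumption}

Assumption \ref{ass:2} holds for every analytic family of even S-unimodal maps with a repelling fixed point on the boundary, provided that the family contains a regular parameter. The dichotomy with \eqref{eq:CE} is \cite[Theorem A]{AM2}. Condition \eqref{eq:trans} is transversality to the hybrid lamination, which fails for at most countably many of these parameters \cite[Sections 4--5]{AM2}. The same is true for quasiquadratic maps, a class which is invariant under smooth changes of coordinates \cite[Section 3]{AM2}. For the quadratic family, both assumptions hold for any compact $J\subset(-\frac14,2)$, with $I_w$ slightly smaller than the maximal invariant interval, and \eqref{eq:trans} follows from \eqref{eq:CE} by \cite{Levin}.

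We use the following standard facts, for which we refer to \cite{dMvS}. If $w$ is regular, then almost every point is attracted to the attracting cycle, and $\mu_w$ denotes the invariant probability on it. If $w$ is stochastic, then all cycles are repelling and there is a unique absolutely continuous invariant probability $\mu_w$. It is ergodic and describes the time averages of almost every point. Its support $\mathcal A_w$ is a cycle of intervals, one of which has $0$ in its interior, and the return map to each of them is topologically mixing. A cycle which meets the interior of one of these intervals is called an \textit{interior cycle}.

\subsection{The reduced problem}

The \textit{drift} of an $f_w$-invariant probability $\nu$ is $\int g(x,w)\,d\nu(x)$, and the drift of a cycle is that of the measure which it carries. For a continuous function $\varphi$ we write $\bar\varphi(w)=\int\varphi(x,w)\,d\mu_w(x)$. A non-empty finite union $X\subset\inter I_w$ of compact intervals is \textit{trapping} if $f_w(X)\subset\inter X$.

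\begin{definition}
\textup{(Extreme drifts and windows)} Let
\[
g_-(w)=\sup_X\min_\nu\int g(x,w)\,d\nu,\qquad g_+(w)=\inf_X\max_\nu\int g(x,w)\,d\nu ,
\]
where $X$ runs over the trapping sets of $f_w$ and $\nu$ over the invariant probabilities on $X$. Let $\mathcal R^\pm$ be the open set of regular parameters $w\in\inter J$ with $\pm\bar g(w)>0$.
\end{definition}

Trapping sets persist under small changes of $w$, so $g_-$ is lower and $g_+$ is upper semicontinuous. If $w$ is regular or stochastic, then $\mu_w$ is supported in the interior of every trapping set, and hence $g_-\le\bar g\le g_+$. Equality holds if $w$ is regular. On an interval where $g_->0$ or $g_+<0$, the \textit{solution} of \eqref{eq:avg} is the Lipschitz function $\bar w$ defined by $\int_{w_0}^{\bar w(t)}dw/\bar g(w)=t$.

\subsection{Typical perturbation fields}

Fix a smooth function $\phi:\R^2\to[0,1]$ which is supported in $(-1,1)^2$ and equal to $1$ on $[-\frac12,\frac12]^2$. A \textit{cell} of level $k\ge0$ is a pair $Q=(k,\mathbf j)$ with $\mathbf j\in\mathbb Z^2$, and we put $\phi_Q(z)=\phi(2^kz-\mathbf j)$. Let
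\[
G_\omega=\omega_0+\sum_{k\ge0}2^{-k^2}\sum_{Q\text{ of level }k}\omega_Q\,\phi_Q ,
\]
where $\omega_0$ and the $\omega_Q$ are independent and uniformly distributed in $[-1,1]^2$. The law of $G_\omega$ has compact support in $C^\infty(\R^2,\R^2)$.

\begin{definition}
\textup{(Almost every field)} A property holds for almost every $G$ if, for every $G_0\in C^\infty(\R^2,\R^2)$, it holds for $G=G_0+G_\omega$ with probability one.
\end{definition}

Such a property is prevalent in the sense of \cite{HSY}. In particular it holds on a dense set.

\begin{definition}
\textup{(Essential convergence)} A set of values $\eps>0$ is thin if it contains only finitely many of the numbers $1/n$, and its part in $(0,\eps_0)$ has measure $O(\eps_0^K)$ as $\eps_0\to0$, for every $K$. A quantity $e(\eps)$ tends to zero essentially if $\{\eps:|e(\eps)|>\eta\}$ is thin for every $\eta>0$.
\end{definition}

Essential convergence thus includes ordinary convergence along $\eps=1/n$.

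\section{Singular limit theorems}\label{sec:results}

Assumptions \ref{ass:1} and \ref{ass:2} are in force throughout. Each statement has a mirror image, obtained by replacing $w$ by $-w$.

\begin{thm}\label{thm:A}
\textup{(Transport)} For almost every $G$ and Lebesgue almost every $z_0\in\mathcal U$ the following holds. Let $y\in\inter J$ satisfy $y>w_0$, and suppose that $g_->0$ on $[w_0,y]$. Let $n_y$ be the first time with $w_n>y$. Then $n_y<\infty$ outside a thin set of $\eps$, and for every continuous $\varphi$,
\begin{equation}\label{eq:A}
\max_{n\le n_y}\left|\,\eps\sum_{i<n}\varphi(z_i)-\int_{w_0}^{w_n}\frac{\bar\varphi(w)}{\bar g(w)}\,dw\right|\to0\quad\text{essentially}.
\end{equation}
In particular $\max_{n\le n_y}|w_n-\bar w(\eps n)|\to0$ essentially, where $\bar w$ solves \eqref{eq:avg}.
\end{thm}

The last assertion is the case $\varphi=1$. The hypothesis holds, for example, if $g>0$. There is no restriction on the bifurcations which take place in $[w_0,y]$.

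The next theorem explains why a sign condition on $\bar g$ alone would not be enough. Put
\[
N_\eps=\eps^{-2}\,(\log(1/\eps))^{-4}.
\]

\begin{thm}\label{thm:B}
\textup{(Pinning)}
\begin{enumerate}
\item[(i)] For almost every $G$ and almost every $z_0$ the following holds. If $y\in\mathcal R^-$ and $y>w_0$, then $w_n<y$ for all $n\le N_\eps$, outside a thin set of $\eps$.
\item[(ii)] Let $w_\ast\in\inter J$ be stochastic, and suppose that $\mathcal A_{w_\ast}$ has an interior cycle of negative drift. Then $\mathcal R^-$ accumulates at $w_\ast$ from both sides. The same holds with positive drift and $\mathcal R^+$.
\end{enumerate}
Consequently, for almost every $G$ and almost every $z_0$, if $w_0$ is stochastic and $\mathcal A_{w_0}$ has interior cycles with drifts of both signs, then $\max_{n\le N_\eps}|w_n-w_0|\to0$ essentially.
\end{thm}

For the quadratic family the two mechanisms account for everything. Let $\mathcal P^\pm=\inter J\setminus\overline{\mathcal R^\mp}$.

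\begin{thm}\label{thm:C}
\textup{(Complete singular limit)} Let $f_w(x)=w-x^2$ and $J\subset(-\frac14,2)$. For almost every $G$, the sets $\mathcal P^\pm$ are disjoint, $g_->0$ on $\mathcal P^+$, and $g_+<0$ on $\mathcal P^-$. For $w_0\in\mathcal P^\pm$, let $\bar w$ be the solution of \eqref{eq:avg}, stopped if it reaches the boundary of $\mathcal P^\pm$. For any other $w_0$, let $\bar w\equiv w_0$. Then for almost every $z_0$ and every $t$ with $\bar w(t)\in\inter J$,
\[
\max_{n\le t/\eps}|w_n-\bar w(\eps n)|\to0\quad\text{essentially}.
\]
If $\lim_{t\to\infty}\bar w(t)\in\inter J$, then the maximum may be taken over $n\le N_\eps$.
\end{thm}

\section{Proofs}\label{sec:proofs}

Sections \ref{sub:prep}--\ref{sub:vary} collect the tools. Section \ref{sub:returns} controls returns to the critical point and is the core of the argument. The theorems are deduced in Section \ref{sub:main}.

\subsection{Preparatory results}\label{sub:prep}

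Fix $G_0$ and let $G=G_0+G_\omega$. These fields are uniformly bounded in $C^1$ near $\mathcal U$. We use the maximum norm on $\R^2$, and write $|E|$ for Lebesgue measure. Positive constants $c,C$ may depend on a reference parameter $w_\ast$, but not on $\eps$, $z_0$ or the coefficients being varied. We always take $\eps$ sufficiently small. Put
\[
L=\log(1/\eps),\qquad \Lambda=\lceil L^3\rceil,\qquad T_0=\lceil L^9\rceil,\qquad T=\lceil L^{10}\rceil,\qquad \delta=\eps L^{11}.
\]
Two levels play a special role. The \textit{coarse} level is $k_c=\lceil L^{1/3}\rceil$, and the \textit{fine} level is $k_f=\lceil4\log_2(1/\eps)\rceil$. We set
\[
\rho=2^{-k_c},\qquad \sigma_c=\eps2^{-k_c^2}=\eps^{1+o(1)},\qquad \sigma_f=\eps2^{-k_f^2}=e^{-O(L^2)}.
\]
Thus $\rho$ is smaller than every negative power of $L$ and larger than every positive power of $\eps$, while $2^{-k_f}\le\eps^4$.

A family of events $\mathcal B_\eps(z_0)$ is \textit{negligible} if $\sup_{z_0}\PP(\mathcal B_\eps(z_0))=O(\eps^K)$ for every $K$. In this case $\sum_n\PP(\mathcal B_{1/n})$ and $\int_0^1\eps^{-K}\PP(\mathcal B_\eps)\,d\eps$ are finite. By Fubini's theorem, for almost every $(\omega,z_0)$ the set of $\eps$ for which $\mathcal B_\eps(z_0)$ occurs is thin. We shall apply this to countably many families.

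If $G$ satisfies a $C^0$-open condition, then so do all fields with the same coefficients up to a sufficiently high level. After conditioning on those coefficients, we may assume that such a condition holds uniformly in the remaining ones. We do this without further comment.

Each $z$ lies in exactly one square $2^{-k}(\mathbf j+[-\frac12,\frac12)^2)$. We call $Q=(k,\mathbf j)$ the \textit{cell of $z$} at level $k$, so that $\phi_Q(z)=1$. An orbit point $z_j$ is \textit{$k$-fresh} if $|z_j-z_i|>2^{1-k}$ for all $i<j$. Passing repeatedly from a point which is not fresh to a nearby earlier one gives
\begin{equation}\label{eq:trace}
\text{every $z_n$ is within $2^{1-k}n$ of a $k$-fresh point $z_j$ with $j\le n$.}
\end{equation}

\begin{lemma}\label{lem:fresh}
\textup{(Fresh coefficients)} Let $\mathcal F_j$ be generated by $z_0,\dots,z_j$ and the coefficients of all levels other than $k$. Let $A\in\mathcal F_j$ be an event on which $z_j$ is $k$-fresh with cell $Q$. Then $A$ does not depend on $\omega_Q$, and on $A$ we have $z_{j+1}=z'+\eps2^{-k^2}\omega_Q$ with $z'$ independent of $\omega_Q$.
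\end{lemma}

\begin{proof}
On $A$ the points $z_0,\dots,z_{j-1}$ are outside the support of $\phi_Q$. Changing $\omega_Q$ therefore leaves $z_0,\dots,z_j$ unchanged. Finally $\phi_Q(z_j)=1$.
\end{proof}

Consequently, a bound on the proportion of values of $\omega_Q$ for which something happens, valid for all values of the other coefficients, is a bound on its conditional probability given $\mathcal F_j$. By summing over $j$, the same is true at stopping times. We write $\omega_Q=(\xi,\zeta)$. The coefficient $\xi$ acts on the fast variable and $\zeta$ on the slow variable.

Given a reference parameter $w_\ast$, write $f_\ast=f_{w_\ast}$. For a sequence $(x_i)$ put
\[
D_{s,t}=\prod_{s\le i<t}|f_\ast'(x_i)|,\qquad A_{s,t}=\sum_{s\le i<t}\frac1{|x_i|\,D_{i,t}} .
\]
Since $|f_\ast'(x)|\asymp|x|$, there is $\vartheta\in(0,\frac12]$ such that
\begin{equation}\label{eq:dist}
\sum_i\frac{|x_i'-x_i|}{|x_i|}\le\vartheta\quad\Longrightarrow\quad\frac12\le\prod_i\left|\frac{f_\ast'(x_i')}{f_\ast'(x_i)}\right|\le2 .
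\end{equation}

\subsection{Expansion near a stochastic parameter}\label{sub:exp}

In this subsection $w_\ast$ is stochastic, and $\delta>0$ is any small number. Put $\ell=\log(1/\delta)$ and $d_k=|Df_\ast^{k-1}(c_1)|$. A \textit{$\delta$-orbit} is a sequence in $I_{w_\ast}$ with
\[
|x_{i+1}-f_\ast(x_i)|\le\delta+\ell^{-2}\dist\big(x_{i+1},\{c_k:1\le k\le\ell^2\}\big).
\]
With the values of Section \ref{sub:prep}, the fast component of an orbit of $H_\eps$ is a $\delta$-orbit as long as $|w_i-w_\ast|\le C\eps T$. The second error term will allow us to close up an almost periodic segment.

\begin{lemma}\label{lem:bind}
\textup{(Binding)} For small $b$ there is an integer $p=p(b)\asymp\log(1/b)$ such that
\[
d_p\ge c\,b^{-1}(\log(1/b))^{-\chi-2},
\]
and such that every $\delta$-orbit with $x_0^2+\delta\le b$ satisfies
\[
|x_k-c_k|\le Cb\,d_k\quad(1\le k\le p),\qquad |x_k-c_k|\le\tfrac12\vartheta k^{-2}|c_k|\quad(1\le k<p).
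\]
In particular $d_k/2\le D_{1,k}\le2d_k$ for $1\le k\le p$.
\end{lemma}

\begin{proof}
Let $p$ be the least $k$ with $b\,d_k>\kappa_1k^{-\chi-2}$, where $\kappa_1$ is a small constant. By \eqref{eq:CE} and $d_k\le C^k$, we have $p\asymp\log(1/b)$ and the stated bound on $d_p$. Also $p\le\ell^2$, because $b\ge\delta$. The distances $y_k=|x_k-c_k|$ therefore satisfy $y_1\le Cb$ and
\[
(1-\ell^{-2})\frac{y_{k+1}}{d_{k+1}}\le\Big(1+C\frac{y_k}{|c_k|}\Big)\frac{y_k}{d_k}+\frac b{d_{k+1}}\qquad(k<p).
\]
Since $\sum1/d_k<\infty$, this gives $y_{k+1}\le Cb\,d_{k+1}$ as long as $\sum_{j\le k}y_j/|c_j|\le\vartheta$, with $C$ independent of $\kappa_1$. For $j<p$, that bound and \eqref{eq:CE} give $y_j/|c_j|\le C\kappa_1j^{-2}$. The induction closes if $\kappa_1$ is small. The last assertion follows from \eqref{eq:dist}.
\end{proof}

\begin{lemma}\label{lem:exp}
\textup{(Expansion)} For each $\alpha\in(\frac12,1)$ there are $c,\lambda,\kappa>0$ and $\gamma\in(0,1)$, with $2\kappa<\lambda$, such that the following holds for all small $\delta$. Let a $\delta$-orbit satisfy $|x_i|\ge\delta^\alpha/2$ for $s\le i<t$. Then:
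\begin{enumerate}
\item[(a)] $D_{s,t}\ge ce^{\lambda(t-s)}\min_{s\le i<t}|x_i|$.
\item[(b)] If $|x_t|\le e^{\kappa(t-i)}|x_i|$ for all $s\le i<t$, then $D_{s,t}\ge ce^{\lambda(t-s)}|x_s|^{-\gamma}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use two known facts about true orbits \cite[Section 2]{BLS}. First, there is $\kappa_0\in(0,1]$ such that, for arbitrarily small $\Delta>0$, every point has $|Df_\ast^n|\ge\kappa_0$ at its first entry time $n\ge0$ into $(-\Delta,\Delta)$. Second, by Ma\~n\'e's theorem, there is $N=N(\Delta)$ such that $|Df_\ast^N|\ge8$ at points which avoid this interval at times $0,\dots,N-1$.

Suppose that $\delta^\alpha/2\le|x_l|\le2\Delta$. Apply Lemma \ref{lem:bind} at time $l$ with $b=x_l^2+\delta$, and call $[l,l+p]$ the \textit{bound period}. Since $x_l^2\le b\le C|x_l|^{1/\alpha}$, we obtain, for small $\Delta$ and $\gamma=(1/\alpha-1)/4$,
\[
p\le C\log(1/|x_l|),\qquad D_{l,l+p}\ge|x_l|^{-3\gamma},\qquad D_{l,l+k}\ge c|x_l|e^{\lambda_0k}\quad(1\le k\le p).
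\]
Choose $\Delta$ so small that also $(2\Delta)^{-\gamma}\ge8/\kappa_0$ and $|x_l|^{1/2}<|c_k|/2$ for $1\le k<p$. The latter is possible by \eqref{eq:CE}. Then choose $\lambda\le\lambda_0$ and $\kappa<\lambda/2$ so small that $e^{\lambda N}\le4$, $e^{\lambda p}\le|x_l|^{-\gamma}$ and $e^{\kappa p}\le|x_l|^{-1/2}$.

Now cut the $\delta$-orbit into pieces, starting at $s$. At the initial time $i$ of a piece, consider the true orbit of $x_i$. For $N$ steps it is $o(1)$-close to the $\delta$-orbit as $\delta\to0$. If it avoids $(-\Delta,\Delta)$ at times $0,\dots,N-1$, the piece has length $N$ and contributes a factor at least $4\ge e^{\lambda N}$. Otherwise it first enters at a time $l-i<N$. Then $|x_l|\le2\Delta$, and we end the piece at $l+p$. It contributes at least
\[
\tfrac12\kappa_0|x_l|^{-3\gamma}\ge e^{\lambda(l+p-i)}|x_l|^{-\gamma}.
\]
The last piece may be incomplete. If $t$ is not strictly inside a bound period, the incomplete piece has length less than $N$ and contributes at least $c$. If $l<t<l+p$, it contributes at least $c|x_l|e^{\lambda(t-l)}$. This proves (a).

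Under the hypothesis of (b), the case $l<t<l+p$ is impossible. It would give $|c_{t-l}|/2\le|x_t|\le e^{\kappa p}|x_l|\le|x_l|^{1/2}$. Hence $D_{s,t}\ge ce^{\lambda(t-s)}$. If $|x_s|<\Delta$, the first piece has $l=s$ and supplies the extra factor $|x_s|^{-\gamma}$. Otherwise this factor is bounded.
\end{proof}

\begin{lemma}\label{lem:mag}
\textup{(Magnification)} Let $0\le\eps\le\delta$ and $p=p(2\delta)$. Let $(x_k,w_k)$ and $(x_k',w_k')$, $0\le k\le p$, be orbits of $H_\eps$ whose fast components are $\delta$-orbits and whose slow components are within $C\delta$ of $w_\ast$. If $|x_0|,|x_0'|\le\delta^{2/3}$, then
\[
|x_p'-x_p|\ge d_p\big(c|w_0'-w_0|-C\eps-C\delta^{4/3}\big).
\]
\end{lemma}

\begin{proof}
By the mean value theorem,
\[
x_{k+1}'-x_{k+1}=\tilde a_k(x_k'-x_k)+\tilde b_k(w_0'-w_0)+O(\eps(k+1)),
\]
where $\tilde a_k$ and $\tilde b_k$ are the values of $\partial_xf$ and $\partial_wf$ at an intermediate point. The term $\tilde a_0(x_0'-x_0)$ is $O(\delta^{4/3})$. By Lemma \ref{lem:bind} and \eqref{eq:dist}, $|\tilde a_1\cdots\tilde a_k|\asymp d_{k+1}$ for $k<p$. For each fixed $k$, as $\delta\to0$, we have $\tilde a_1\cdots\tilde a_k\to Df_\ast^k(c_1)$ and $\tilde b_k\to\partial_wf(c_k,w_\ast)$. Solving the recursion and using dominated convergence gives
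\[
\frac{x_p'-x_p}{\tilde a_1\cdots\tilde a_{p-1}}=(\Theta+o(1))(w_0'-w_0)+O(\eps+\delta^{4/3}).
\]
The claim follows from \eqref{eq:trans}.
\end{proof}

\subsection{Varying one coefficient}\label{sub:vary}

We return to $\delta=\eps L^{11}$. The first lemma says that, in the absence of very close returns, the feedback from $x$ to $w$ can be ignored in the variational equation. Let $(a_i,b_i)$ be the first row of $DH_\eps(z_i)$.

\begin{lemma}\label{lem:tangent}
\textup{(Variational equation)} Let $\alpha\in(\frac12,1)$. Consider an orbit segment $z_s,\dots,z_t$ with $t-s\le T$ and $|w_i-w_\ast|\le C\eps T$. Suppose that $|x_i|\ge\delta^\alpha/2$ for $s\le i<t$, and that $D_{l,i}\ge c\delta^\alpha$ for $s\le l\le i\le t$. Let
\[
(u_{i+1},v_{i+1})=DH_\eps(z_i)(u_i,v_i)+(r_i,r_i'),
\]
and put
\[
\Pi_i=a_s\cdots a_{i-1},\qquad \tilde v_i=v_s+\sum_{s\le l<i}r_l',\qquad \tilde u_i=u_s+\sum_{s\le l<i}\frac{b_l\tilde v_l+r_l}{\Pi_{l+1}} .
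\]
Then $|\Pi_i|=(1+o(1))D_{s,i}$, and
\[
|u_i/\Pi_i-\tilde u_i|\le\eps^{(1-\alpha)/2}\max_{l\le i}\big(|\tilde u_l|+|\tilde v_l|\big).
\]
\end{lemma}

\begin{proof}
We have $a_i=f_\ast'(x_i)(1+O(\delta^{1-\alpha}))$. This gives the first assertion, for every subsegment. The quotient $U_i=u_i/\Pi_i$ is given by the formula for $\tilde u_i$ with $v_l$ in place of $\tilde v_l$. By the second row of $DH_\eps$ and Gronwall's inequality,
\[
|v_l-\tilde v_l|\le C\eps\sum_{s\le k<l}(|u_k|+|\tilde v_k|).
\]
Moreover $|u_k/\Pi_{l+1}|\le C|U_k|/D_{k,l+1}\le C\delta^{-\alpha}|U_k|$, and $1/|\Pi_{l+1}|\le C\delta^{-\alpha}$. Hence
\[
|U_i-\tilde u_i|\le C\eps T^2\delta^{-\alpha}\max_{k\le i}(|U_k|+|\tilde v_k|).
\]
The prefactor is $\eps^{1-\alpha+o(1)}$, so $U_k$ may be replaced by $\tilde u_k$ on the right.
\end{proof}

Let $\xi\mapsto(x_i(\xi))_{s\le i\le t}$, $\xi\in[-1,1]$, be a $C^1$ family of sequences. We say that $\xi$ is \textit{$i$-close} to $\xi_0$ if
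\[
\sum_{s\le l<i}\frac{|x_l(\xi)-x_l(\xi_0)|}{|x_l(\xi_0)|}\le\vartheta .
\]
In this case $|x_l(\xi)|\ge|x_l(\xi_0)|/2$ for $l<i$. By \eqref{eq:dist}, all products $D_{l,l'}$ with $l\le l'\le i$ agree at $\xi$ and $\xi_0$ up to a factor $2$.

\begin{lemma}\label{lem:pull}
\textup{(Distortion)} Let $m,R>0$ and $\Gamma\ge1$. Let $\mathcal G\subset[-1,1]$ be a Borel set such that every $\xi_0\in\mathcal G$ satisfies:
\begin{enumerate}
\item[(i)] $A_{s,t}(\xi_0)\le1/R$ and $mD_{s,t}(\xi_0)\ge R$;
\item[(ii)] $|\partial_\xi x_i(\xi)|\le\Gamma mD_{s,i}(\xi_0)$ whenever $s\le i\le t$ and $\xi$ is $i$-close to $\xi_0$;
\item[(iii)] $|\partial_\xi x_t(\xi)|\ge mD_{s,t}(\xi_0)/\Gamma$ whenever $\xi$ is $t$-close to $\xi_0$.
\end{enumerate}
Then $|\{\xi\in\mathcal G:x_t(\xi)\in E\}|\le C\Gamma^2|E|/R$ for every Borel set $E$.
\end{lemma}

\begin{proof}
Let $U$ be the set of $\xi\in[-1,1]$ with $|\xi-\xi_0|<r:=\vartheta R/(\Gamma mD_{s,t}(\xi_0))$. Since $r\le1$, we have $|U|\ge r$. If all points of $U$ are $i$-close to $\xi_0$, then (ii) gives $|x_l(\xi)-x_l(\xi_0)|\le\vartheta R/D_{l,t}(\xi_0)$ on $U$ for $l\le i$. By (i), they are then $(i+1)$-close. By induction they are $t$-close. So $x_t$ is monotone on $U$ by (iii), and
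\[
|U\cap x_t^{-1}(E)|\le\frac{\Gamma|E|}{mD_{s,t}(\xi_0)}\le\frac{\Gamma^2|E|}{\vartheta R}\,|U| .
\]
Every compact subset of $\mathcal G$ is covered by finitely many such intervals with multiplicity at most two. Summation gives the result.
\end{proof}

Our first application is to regular parameters.

\begin{lemma}\label{lem:capture}
\textup{(Capture)} Let $y\in\inter J$ be regular. There are an integer $M$ and a relatively open set $V\subset I_y$, with $f_y(\overline V)\subset V$ and $\overline V$ in the basin of the attracting cycle, with the following property. For each $\eta>0$ there is a neighbourhood $B$ of $y$ such that, for small $\eps$, the following holds. Let $z_j$ be fine-fresh with cell $Q$ and $w_j\in B$. Suppose that, for every value of $\omega_Q$, the points $z_{j+1},\dots,z_{j+M}$ avoid the support of $\phi_Q$. Then $x_{j+\Lambda}\in V$, except for a proportion at most $\eta$ of the values of $\omega_Q$.
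\end{lemma}

\begin{proof}
Take for $V$ a high preimage of a small trapping neighbourhood of the cycle, so that $0\in V$. For small $B$ and $\eps$, the fast variable cannot leave $V$ while $w$ is near $B$. We use $w_\ast=w_j$ as reference parameter. By Ma\~n\'e's theorem and continuity, there are $c,\lambda>0$, independent of small $B$, such that $D_{l,i}\ge ce^{\lambda(i-l)}$ along segments outside $V$ of length at most $\Lambda$.

Let $E_N$ be the set of points which $f_y^N$ does not send into $f_y(V)\cup V'$, where $V'$ is a neighbourhood of the cycle with closure in $V$. Then $|E_N|\to0$. Fix $N$ and $\zeta$, and put $s=j+1$ and $t=j+\Lambda-N$. Let $\mathcal G$ be the set of $\xi$ for which $x_s,\dots,x_t\notin V$. On $\mathcal G$ we have $A_{s,t}\le C$ and $\sigma_fD_{s,t}\ge1$.

Apply Lemma \ref{lem:tangent} to the $\xi$-derivative along an $i$-close orbit. Here $u_s=\sigma_f$, $v_s=0$, $r_l=\sigma_f\phi_Q(z_l)$ and $r_l'=0$. Since $r_l=0$ for $l\le j+M$, we get $|\tilde u_i-\sigma_f|\le C\sigma_fe^{-\lambda M}\le\sigma_f/4$ for a suitable $M$. So Lemma \ref{lem:pull} applies with $m=\sigma_f$, $\Gamma=4$ and a constant $R$ independent of $N$. It shows that $|\{\xi\in\mathcal G:x_t\in E_N\}|\le C|E_N|$.

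If $B$ and $\eps$ are small in terms of $N$, then $x_{j+\Lambda}\notin V$ forces $\xi\in\mathcal G$ and $x_t\in E_N$. Choose $N$ with $C|E_N|\le\eta$, and then choose $B$.
\end{proof}

\subsection{Returns to the critical point}\label{sub:returns}

A \textit{positive box} is a set $\mathcal T=X\times J'$, where $J'\subset\inter J$ is a compact interval, such that for every $w\in J'$ the set $X$ is trapping and all invariant probabilities on $X$ have positive drift. These properties persist on a neighbourhood of $J'$. We fix a positive box.

By compactness there is $N$ such that the averages $\frac1N\sum_{i<N}g\circ H_0^i$ are bounded below by a positive constant near $\mathcal T$. The function $\psi=\sum_{i<N}(1-\frac{i+1}N)\,g\circ H_0^i$ satisfies $g+\psi\circ H_0-\psi=\frac1N\sum_{i<N}g\circ H_0^i$. Hence $\hat w=w+\eps\psi$ satisfies
\begin{equation}\label{eq:mono}
c\eps\le\hat w(z_{n+1})-\hat w(z_n)\le C\eps
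\end{equation}
along an orbit in $\mathcal T$, until it leaves that neighbourhood of $J'$. In particular, such a segment meets the support of any fine $\phi_Q$ at most once.

Fix a stochastic parameter $w_\ast\in\inter J'$. All orbits in this subsection start in $\mathcal T$ within $3\eps T$ of $\{w=w_\ast\}$, and are followed for at most $T$ steps.

We choose constants in the following order. Let $\theta\in(0,1)$ be so small that $(\sup\|DH_\eps\|+1)^{\theta L}\le\eps^{-1/8}$. Let $\lambda_1$ be the rate given by Lemma \ref{lem:exp} for the exponent $2/3$. Choose $\alpha\in(\frac23,1)$ with $1-\alpha<\theta\lambda_1/2$, and let $\lambda,\kappa,\gamma$ be the constants of Lemma \ref{lem:exp} for this $\alpha$. Finally choose
\[
0<\beta<\min(\alpha\gamma,\theta\lambda_1/2),\qquad R_0=\delta^{\alpha-\beta}.
\]
A time $t$ is \textit{deep} if $|x_t|<\delta^\alpha$. If $t$ is the first deep time in $[s,\infty)$, then Lemma \ref{lem:exp}(b) applies to every $[i,t]$ with $s\le i<t$. It gives
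\begin{equation}\label{eq:deep}
D_{s,t}\ge ce^{\lambda(t-s)},\qquad A_{s,t}\le C\delta^{-\alpha(1-\gamma)}\le1/R_0 .
\end{equation}
Note also that Lemma \ref{lem:exp}(a) supplies the hypothesis on $D_{l,i}$ in Lemma \ref{lem:tangent}.

Choose $M_0$ with $2\sum_{k>M_0}e^{-\lambda k}\le\frac14$. Let $\mathcal E$ consist of the points $c_k$ with $0\le k\le L^2$ and the finitely many periodic points of $f_\ast$ of period at most $M_0$.

\begin{lemma}\label{lem:trial}
\textup{(One coarse coefficient breaks a pair of returns)} Let $z_j$ be coarse-fresh with cell $Q$, where $j\le T_0$, and suppose that $\dist(x_j,\mathcal E)\ge\rho^{1/2}$. Then the proportion of values of $\omega_Q$ for which $(j,j+2\Lambda]$ contains two deep times is at most $\eps^{\beta/2}$.
\end{lemma}

\begin{proof}
Suppose that there are two such times. Let $t_1$ be the first time after $j$ with $|x_{t_1}|<\delta^{2/3}$. If $t_1$ is late we vary $\xi$, and if it is early we vary $\zeta$.

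\medskip
\textit{Case 1: $t_1-j>\theta L$.} Put $s=j+1$. Fix $\zeta$ and $t\le j+2\Lambda$. Let $\mathcal G$ be the set of $\xi$ for which this case occurs and $t$ is the first deep time after $j$. Apply Lemma \ref{lem:exp}(b) with exponent $2/3$ on $[s,t_1]$, and with exponent $\alpha$ on $[t_1,t]$. This gives $D_{s,t}\ge c\eps^{-\theta\lambda_1}$. By the choice of $\alpha$ and $\beta$, we have $\sigma_cD_{s,t}\ge R_0$. Together with \eqref{eq:deep}, this is hypothesis (i) of Lemma \ref{lem:pull}.

For (ii) and (iii) we must control later visits to the support of $\phi_Q$. Suppose that $\phi_Q(z_i)\ne0$ for some $i>j$, along an orbit with $|x_l|\ge\delta^\alpha/2$ for $j\le l<i$. Then $|x_i-x_j|\le2\rho$. If $i-j\le M_0$, then $|f_\ast^{i-j}(x_j)-x_j|\le C\rho$. As all cycles are hyperbolic, $x_j$ would be within $C\rho$ of $\mathcal E$, which is excluded. So $i-j>M_0$.

Next, the periodic repetition of $x_j,\dots,x_{i-1}$ is a $\delta$-orbit, because the error in closing it is at most $\delta+2\rho\le\delta+\ell^{-2}\rho^{1/2}$. Apply Lemma \ref{lem:exp}(a) to $n$ repetitions, take $n$-th roots, and let $n\to\infty$. We obtain $D_{j,i}\ge e^{\lambda(i-j)}$. Since $f_\ast'(x_i)/f_\ast'(x_j)=1+o(1)$, it follows that $|\Pi_{i+1}|\ge\frac12e^{\lambda(i-j)}$.

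Now use Lemma \ref{lem:tangent} with $u_s=\sigma_c$, $v_s=0$, $r_l=\sigma_c\phi_Q(z_l)$ and $r_l'=0$. By the choice of $M_0$, we have $|\tilde u_i-\sigma_c|\le\sigma_c/4$. Hence (ii) and (iii) hold with $m=\sigma_c$ and $\Gamma=4$. Lemma \ref{lem:pull}, with $E=(-\delta^\alpha,\delta^\alpha)$, gives $|\mathcal G|\le C\delta^\beta$.

\medskip
\textit{Case 2: $t_1-j\le\theta L$.} There is a deep time in $(t_1,j+2\Lambda]$. Fix $\xi$, $t_1$ and $t$. Let $\mathcal G$ be the set of $\zeta$ which realize this $t_1$, and for which $t$ is the first deep time after $t_1$. We may assume that $\mathcal G\ne\emptyset$. Put $s=t_1+1$ and $(u_i,v_i)=\partial_\zeta z_i$.

By the choice of $\theta$, we have $|\partial_\zeta z_i|\le L\sigma_c\eps^{-1/8}$ for $j<i\le t_1$ and all $\zeta\in[-1,1]$. Therefore $|x_{t_1}|\le2\delta^{2/3}$ for all $\zeta$, and
\[
v_{t_1}=\sigma_c\Big(\sum_{j\le l<t_1}\phi_Q(z_l)+o(1)\Big).
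\]
All terms of the sum are non-negative, and the first is $1$. Also $\phi_Q(z_{t_1})=0$, because $0\in\mathcal E$, and $|a_{t_1}u_{t_1}|\le C\delta^{2/3}L\sigma_c\eps^{-1/8}=o(\sigma_c)$. Thus
\[
\tfrac12\sigma_c\le v_s\le2L\sigma_c,\qquad u_s=\big(\partial_wf(0,w_\ast)+o(1)\big)v_s .
\]

Lemma \ref{lem:bind} applies at time $t_1$ with $b=2\delta$, for all $\zeta$. There is no deep time strictly between $t_1$ and $t_1+p$, so $t\ge t_1+p$. Moreover $d_p=\delta^{-1+o(1)}$. For $\zeta\in\mathcal G$, \eqref{eq:deep} applied from time $t_1+p$ gives $D_{s,t}\ge cd_p$, and so $\sigma_cD_{s,t}\ge\eps^{o(1)}\ge R_0$. With \eqref{eq:deep}, this is hypothesis (i).

For $s\le l\le t_1+p$ the product $D_{s,l}$ grows exponentially, by Lemma \ref{lem:bind}. For $t_1+p\le l\le t$, Lemma \ref{lem:exp}(a) gives $D_{s,l}\ge cd_p\delta^\alpha e^{\lambda(l-t_1-p)}$, where $d_p\delta^\alpha\ge\delta^{-(1-\alpha)/2}$ and $p\le CL$. Hence there is $\lambda'>0$ such that
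\[
D_{s,l}\ge ce^{\lambda'(l-s)}\qquad(s\le l\le t).
\]
The same bound holds for $l\le i$ along $i$-close orbits.

Apply Lemma \ref{lem:tangent} with $r_l=0$ and $r_l'=\sigma_c\phi_Q(z_l)$. Then $v_s\le\tilde v_l\le(1+2(l-s))v_s$, so $|\tilde u_i|\le Cv_s$. For each fixed $k$, the point $x_{t_1+k}$ is within $O(\delta^{2/3})$ of $c_k\in\mathcal E$, so that $\phi_Q(z_{t_1+k})=0$. Consequently
\[
\tilde v_{t_1+k}=v_s,\qquad b_{t_1+k}\to\partial_wf(c_k,w_\ast),\qquad \Pi_{t_1+k+1}\to Df_\ast^k(c_1).
\]
Dominated convergence gives $\tilde u_t=(\Theta+o(1))v_s$. By \eqref{eq:trans}, hypotheses (ii) and (iii) hold with $m=\sigma_c$ and $\Gamma=CL$. Lemma \ref{lem:pull} gives $|\mathcal G|\le CL^2\delta^\beta$.

Summing over the $O(\Lambda^2)$ choices of $t_1$ and $t$ in the two cases completes the proof.
\end{proof}

Call a point \textit{resonant} if, along its orbit, every $\Lambda$ consecutive times in $[0,T_0]$ include a deep time.

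\begin{lemma}\label{lem:res}
\textup{(Resonance is improbable)}
\begin{enumerate}
\item[(i)] Fix $z\in\mathcal T$ within $3\eps T$ of $\{w=w_\ast\}$, and fix all coefficients except the coarse ones. Then $z$ is resonant with probability at most $e^{-cL^3}$.
\item[(ii)] For any $z_0\in\mathcal U$, the following event has probability at most $e^{-cL^3}$: there is $j\le2\eps^{-2}$ such that $z_j\in\mathcal T$ is fine-fresh, $|w_j-w_\ast|\le2\eps T$, and $z_{j+1}$ is resonant.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Suppose that $z$ is resonant, and let $p=p(2\delta)$. There are at least $L^6/2$ deep times $t\le T_0-3\Lambda$. Any two of them, $t<t'$, differ by at least $p\ge cL$. Hence $w_{t'}-w_t\ge c\eps L$ by \eqref{eq:mono}. Lemma \ref{lem:mag} gives
\[
|x_{t'+p}-x_{t+p}|\ge c\,\eps L\,d_p\ge L^{-\chi-13}.
\]
This is much larger than $\rho^{1/2}$, and $\mathcal E$ has at most $2L^2$ points. So at least $L^6/4$ of the points $x_{t+p}$ are at distance at least $2\rho^{1/2}$ from $\mathcal E$. By \eqref{eq:trace}, each corresponding orbit point is within $2\rho T_0\le\rho^{1/2}$ of a coarse-fresh point which is no later than itself. These fresh points are distinct. There are therefore at least $L^6/4$ times $j\le T_0-2\Lambda$ which satisfy the hypotheses of Lemma \ref{lem:trial}.

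For an arbitrary orbit, define \textit{trials} as follows. The first trial is the first time which satisfies these hypotheses. Each later trial is the first such time more than $2\Lambda$ steps after the preceding trial. A trial at time $j$ \textit{succeeds} if $(j,j+2\Lambda]$ contains two deep times. Trials are stopping times, and the outcome of each is known when the next begins. By Lemmas \ref{lem:fresh} and \ref{lem:trial}, the probability that the first $\lceil L^2\rceil$ trials exist and succeed is at most $\eps^{\beta L^2/2}=e^{-\beta L^3/2}$. For a resonant point there are at least $L^6/(4(2\Lambda+1))>\lceil L^2\rceil$ trials before time $T_0-2\Lambda$, and they all succeed.

(ii) Fix $j$ and the fine cell $Q$ of $z_j$. By Lemma \ref{lem:fresh}, given all coefficients except $\omega_Q$, the point $z_{j+1}$ has density at most $\sigma_f^{-2}$. By \eqref{eq:mono}, the following $T$ points avoid the support of $\phi_Q$. They are therefore iterates of $z_{j+1}$ under the map with $\omega_Q$ set to zero. The probability for this $j$ and $Q$ is thus at most
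\[
\sigma_f^{-2}\int\PP\big(z\text{ is resonant for the map with }\omega_Q=0\big)\,dz\le C\sigma_f^{-2}e^{-cL^3},
\]
where the integral is over the points $z$ allowed in (i). Now $\sigma_f^{-2}=e^{O(L^2)}$, and there are $O(\eps^{-10})$ pairs $(j,Q)$.
\end{proof}

We now average over blocks of $T$ iterates. From here on $\mathcal F_j$ refers to the fine level, and $\dW$ is the Wasserstein distance of order one. Let $z_0\in\mathcal U$ be arbitrary. Let $\tau$ be the first entry time into $\mathcal T$, and let $\tau'$ be the first later time with $w_n>\max J'$. Suppose that $\tau<n\le\tau'$, and that $w_n\in J'$ is at distance at least $\eps$ from $\partial J'$. Then $z_n$ is fine-fresh. Indeed, it is at distance at least $\eps$ from the complement of $\mathcal T$, which contains the points before time $\tau$, and it is separated from the other earlier points by \eqref{eq:mono}.

\begin{lemma}\label{lem:block}
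\textup{(Averaging on a block)} Let $w_\ast\in\inter J'$ be regular or stochastic. For a time $j$ with $\tau<j\le\tau'$ and $|w_j-w_\ast|\le2\eps T$, put
\[
\nu=\frac1T\sum_{j\le i<j+T}\delta_{x_i},\qquad Y=\dW(\nu,\mu_{w_\ast}).
\]
If $w_\ast$ is stochastic and $z_{j+1}$ is resonant, put $Y=0$ instead. Then $\EE[Y\mid\mathcal F_j]\to0$ as $\eps\to0$, uniformly in $z_0$, $j$ and the history.
\end{lemma}

\begin{proof}
Every limit of $\nu$ as $\eps\to0$ is $f_\ast$-invariant. If $w_\ast$ is regular, then Lemma \ref{lem:capture} shows that, with conditional probability tending to one, the orbit is in $V$ from time $j+\Lambda$ to the end of the block. The only invariant probability on $\overline V$ is $\mu_{w_\ast}$, which proves this case.

Let $w_\ast$ be stochastic. All probabilities below are conditional on $\mathcal F_j$. For $j+\Lambda<t<j+T$, put $s=t-\Lambda$, and call $t$ \textit{clean} if $[s,t)$ contains no deep time. We vary the coefficient $\xi$ of the fine cell of $z_{s-1}$. Its support is not visited again, so Lemma \ref{lem:tangent} applies with $\tilde u_i=\sigma_f$ and $\tilde v_i=0$. Hence, as long as no deep time has occurred, hypotheses (ii) and (iii) of Lemma \ref{lem:pull} hold with $m=\sigma_f$ and $\Gamma=4$. Since $\sigma_f=e^{-O(L^2)}$, an expansion by $e^{c\Lambda}$ gives $\sigma_fD\ge1$. By \eqref{eq:deep} we therefore have
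\begin{equation}\label{eq:clean}
\PP(t\text{ is clean and deep})\le C\delta^\beta .
\end{equation}

We claim that for every fixed small $r>0$ and every open set $E$,
\begin{equation}\label{eq:ac}
\PP(t\text{ is clean},\ x_t\in E)\le Cr^{-2}|E|+Cr^\gamma .
\end{equation}
Suppose first that $|x_l|\ge re^{-\kappa(t-l)}$ for all $l\in[s,t)$. Lemma \ref{lem:exp}(a) gives $D_{i,t}\ge cre^{(\lambda-\kappa)(t-i)}$. Thus $A_{s,t}\le Cr^{-2}$ and $\sigma_fD_{s,t}\ge1$. Lemma \ref{lem:pull} yields the first term in \eqref{eq:ac}.

Otherwise let $l\in[s,t)$ minimize $|x_l|e^{\kappa(t-l)}$. Then
\[
\delta^\alpha\le|x_l|<re^{-\kappa(t-l)},\qquad |x_l|\le e^{\kappa(l-i)}|x_i|\quad(s\le i<l).
\]
The first pair of inequalities shows that $l-s\ge\Lambda/2$. The last inequality allows us to use Lemma \ref{lem:exp}(b) on each $[i,l]$. This gives $\sigma_fD_{s,l}\ge1$ and
\[
A_{s,l}\le C\sum_{i<l}|x_i|^{\gamma-1}e^{-\lambda(l-i)}\le C|x_l|^{\gamma-1}.
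\]
Apply Lemma \ref{lem:pull} with final time $l$ and $R=c(r')^{1-\gamma}$. It shows that this situation occurs with $r'\le|x_l|<2r'$ with probability at most $C(r')^\gamma$. Summing over dyadic $r'<re^{-\kappa(t-l)}$, and then over $l$, yields the second term in \eqref{eq:ac}.

If $z_{j+1}$ is not resonant, then some time $t\le j+T_0+2$ is clean. By \eqref{eq:clean}, except with probability $CT\delta^\beta$, all later times in the block are clean as well. Since $T_0/T\to0$, \eqref{eq:ac} gives
\begin{equation}\label{eq:ac2}
\EE\big[\nu(E)\,\mathbf 1_{\{z_{j+1}\text{ not resonant}\}}\big]\le Cr^{-2}|E|+Cr^\gamma+o(1).
\end{equation}

Suppose that the lemma fails. Then there is a sequence of values $\eps\to0$ and histories along which $\EE Y\ge\eta>0$. Along this sequence, non-resonance has probability at least $c\eta$. Condition on it, and pass to a subsequence along which $\nu$ converges in law to a random invariant probability $\nu_\infty$. By \eqref{eq:ac2}, the mean of $\nu_\infty$ gives each open set $E$ mass at most $C\eta^{-1}(r^{-2}|E|+r^\gamma)$, for every small $r$. It is therefore absolutely continuous, and so it equals $\mu_{w_\ast}$. As $\mu_{w_\ast}$ is ergodic, $\nu_\infty=\mu_{w_\ast}$ almost surely. This contradicts $\EE Y\ge\eta$.
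\end{proof}

\subsection{Proof of the main results}\label{sub:main}

\subsubsection{Proof of Theorem \ref{thm:A}}

We first treat a single positive box, with $\tau$ and $\tau'$ as above. By \eqref{eq:mono}, $\tau'-\tau\le C/\eps$.

\begin{proposition}\label{prop:box}
For every Lipschitz $\varphi$ and $\eta>0$, the following event is negligible: $\tau\le\eps^{-2}$ and
\[
\max_{\tau\le n\le\tau'}\left|\,\eps\sum_{\tau\le i<n}\varphi(z_i)-\int_{w_\tau}^{w_n}\frac{\bar\varphi}{\bar g}\,dw\right|>\eta .
\]
\end{proposition}

\begin{proof}
It suffices to obtain the bound $C\eta$, with $C$ independent of $\eta$. The map $w\mapsto\mu_w$ is measurable, being almost everywhere the limit of averaged images of normalized Lebesgue measure. Let $W(\eps_0)$ be the set of regular or stochastic $w_\ast\in\inter J'$ such that, for all $\eps\le\eps_0$:
\begin{enumerate}
\item[(a)] the conditional expectation in Lemma \ref{lem:block} is at most $\eta$;
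\item[(b)] if $w_\ast$ is stochastic, the event in Lemma \ref{lem:res}(ii) has probability at most $e^{-L^2}$;
\item[(c)] the mean of $\dW(\mu_w,\mu_{w_\ast})$ over $|w-w_\ast|\le r$ is at most $\eta$, for all $r\le\eps_0^{1/2}$.
\end{enumerate}
By the two lemmas, Assumption \ref{ass:2} and the Lebesgue differentiation theorem, these sets increase to a set of full measure in $J'$ as $\eps_0\to0$. Outer measure is continuous along increasing unions. We can therefore fix $W=W(\eps_0)$ with $|J'\setminus\overline W|\le\eta$. Choose an $\eps T$-dense subset of $W$ with $O(1/\eps)$ points.

Cut the time interval $(\tau,\tau']$ into blocks of length $T$. There are $O(1/(\eps T))$ of them, and an incomplete last block contributes $O(\eps T)$. Call a block \textit{covered} if its initial value $w_j$ is within $2\eps T$ of a chosen point, and assign such a point $w_\ast$ to it.

For an uncovered block, the interval $[w_j,w_j+c\eps T]$ misses $\overline W$. These intervals are disjoint by \eqref{eq:mono}. So there are at most $C\eta/(\eps T)$ uncovered blocks. Since $\bar g\ge c$, they contribute $O(\eta)$ to both the sum and the integral.

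For the $m$-th block let $Y_m$ be the variable of Lemma \ref{lem:block} if the block is covered, and zero otherwise. It is bounded, it is determined at the end of the block, and by (a) its conditional expectation at the start of the block is at most $\eta$. By the Azuma--Hoeffding inequality,
\[
\eps T\sum_mY_m\le C\eta ,
\]
except with probability $e^{-c\eta^2/(\eps T)}$. By (b) and a union bound, outside a negligible event no covered block is resonant. Then $Y_m=\dW(\nu,\mu_{w_\ast})$ for all covered blocks. For such a block,
\[
\eps\sum_{j\le i<j+T}\varphi(z_i)=\eps T\big(\bar\varphi(w_\ast)+O(Y_m+\delta)\big),\qquad w_{j+T}-w_j=\eps T\big(\bar g(w_\ast)+O(Y_m+\delta)\big).
\]
By (c) and $\bar g\ge c$,
\[
\int_{w_j}^{w_{j+T}}\frac{\bar\varphi}{\bar g}\,dw=(w_{j+T}-w_j)\frac{\bar\varphi(w_\ast)}{\bar g(w_\ast)}+O(\eta\eps T).
\]
So on this block the sum and the integral differ by $O(\eps T(Y_m+\eta))$. Summation over the blocks proves the proposition.
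\end{proof}

Apply the proposition to all boxes made of rational intervals, to a countable dense set of Lipschitz functions, and to all rational $\eta$. For almost every $(G,z_0)$, each of these estimates holds outside a thin set of $\eps$. They extend to continuous $\varphi$ by uniform approximation.

Suppose that $g_->0$ on $[w_0,y]$. By compactness there are rational positive boxes $\mathcal T_i=X_i\times J_i$, $1\le i\le k$, such that the interiors of the $J_i$ cover $[w_0,y]$ in increasing order. We may arrange that only consecutive intervals meet, and that $w_0$ lies in $J_1$ only. For almost every $z_0$, the time averages of $x_0$ under $f_{w_0}$ converge to $\mu_{w_0}$, which is supported in $\inter X_1$. Hence the orbit of $H_\eps$ enters $\mathcal T_1$ within a number of steps which is bounded as $\eps\to0$.

Suppose that the orbit enters $\mathcal T_i$ to the left of $J_{i+1}$. There is a continuous $\varphi\ge0$, supported in $\mathcal T_{i+1}$, with $\int_{J_i\cap J_{i+1}}\bar\varphi/\bar g>0$. The estimate for $\mathcal T_i$ and this $\varphi$ shows that the orbit enters $\mathcal T_{i+1}$ before it leaves $J_i$ on the right, and so to the left of $J_{i+2}$. By induction it passes through all the boxes within $O(1/\eps)$ steps. The time intervals to which the $k$ estimates apply overlap. Adding the estimates gives \eqref{eq:A}. \qed

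\subsubsection{Proof of Theorem \ref{thm:B}}

Fix a countable dense set $\mathcal D$ of regular parameters. Each has countably many cycles. Adding a constant to $g$ shifts all drifts by that constant, so the coefficient $\omega_0$ ensures that almost surely none of these cycles has zero drift. The following statement is slightly more general than (i), with a view to Theorem \ref{thm:C}.

\begin{proposition}\label{prop:barrier}
Let $y\in\mathcal D\cap\mathcal R^-$, suppose that no cycle of $f_y$ has zero drift, and let $V$ be as in Lemma \ref{lem:capture}. Let $B=[y-2b,y+2b]$ with $b$ sufficiently small. Let $\tau$ be a stopping time of the orbit such that $w_\tau<y-2b$, and such that $x_i\in V$ whenever $i<\tau$ and $w_i\in B$. Then the event that $w_n\ge y+2b$ for some $n\in[\tau,N_\eps]$ is negligible.
\end{proposition}

\begin{proof}
For small $b$ and $\eps$, no point over $B$ returns to within $2\eps^4$ of itself in at most $M$ steps. Otherwise a limit of such points would lie on a cycle of $f_y$, and dividing the displacement in $w$ by $\eps$ would show that this cycle has zero drift. So Lemma \ref{lem:capture} applies to every fine-fresh point over $B$. We use it with $\eta=1/16$.

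The attracting cycle has negative drift. Hence, for small $b$, an orbit in $V\times B$ stays there until it leaves $B$ on the left, and its slow variable never exceeds its initial value by more than $C\eps$.

Let $C_1$ be a large constant. Put $y_m=y+mC_1\eps\Lambda$ for $0\le m<m_1=\lfloor b/(C_1\eps\Lambda)\rfloor$. Let $\tau_m$ be the first time $n\ge\tau$ at which $w_n\ge y_m$ and either $z_n$ is fine-fresh or $\dist(x_n,V)\le2\eps^2$.

Suppose that $n\le N_\eps$ is the first time after $\tau$ with $w_n\ge y_m+\eps$. We claim that $\tau_m\le n$. By \eqref{eq:trace}, $z_n$ is within $2\eps^2$ of a fine-fresh point $z_i$ with $i\le n$. If $i\ge\tau$, then $\tau_m\le i$. If $i<\tau$, then $x_i\in V$, and the time $n$ itself qualifies. It follows that, whenever $\tau_m\le N_\eps$, we have $w_{\tau_m}\le y_m+C\eps$. For large $C_1$ this implies $\tau_{m+1}>\tau_m+\Lambda$.

Say that $\tau_m$ is a \textit{capture} if $x_{\tau_m+\Lambda}\in V$. This is certain if $\dist(x_{\tau_m},V)\le2\eps^2$. Otherwise it has conditional probability at least $15/16$, by Lemmas \ref{lem:fresh} and \ref{lem:capture}. After a capture, the orbit must leave $B$ on the left before it can reach $y_{m+1}$. Hence $\tau_{m+1}-\tau_m\ge c/\eps$.

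If the orbit reaches $y+2b$ by time $N_\eps$, then all $m_1$ times $\tau_m$ have occurred by then. At most $C\eps N_\eps+1=o(m_1)$ of them are captures. The probability that they all occur and at least half are not captures is at most $2^{m_1}16^{-m_1/2}=2^{-m_1}$.
\end{proof}

Since $\mathcal R^-$ is open, any $y\in\mathcal R^-$ with $y>w_0$ has a point of $\mathcal D\cap\mathcal R^-$ in $(w_0,y)$. Proposition \ref{prop:barrier} at that point, with $\tau=0$ and a small rational $b$, proves (i).

We turn to (ii), which is related to a result of Thunberg \cite{Thunberg} for Benedicks--Carleson parameters. Let $q$ be a point of the given cycle in the interior of one of the intervals of $\mathcal A_{w_\ast}$.

\medskip
\textit{Step 1: small intervals cover $q$ quickly.} Lemma \ref{lem:exp} applies to every true orbit segment which avoids $0$, on taking $\delta$ small enough. Let $Z$ be an interval on which $f_\ast^n$ is monotone. By part (a), the points of $Z$ with $|f_\ast^i(x)|\ge e^{-\lambda n/2}$ for all $i<n$ have $|Df_\ast^n|\ge ce^{\lambda n/2}$. By part (b), those for which this inequality first fails at time $i$ have $|Df_\ast^i|\ge c$. Hence $|Z|\le Cne^{-\lambda n/2}$.

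An interval $Y$ of small length $r$ therefore contains two consecutive critical points of $f_\ast^n$, for some $n\le C\log(1/r)$. They are mapped to $0$ at different times $n_1<n_2<n$. So $f_\ast^{n_2}(Y)$ contains $0$ and $c_{n_2-n_1}$, and has length at least $cn^{-\chi}\ge\sqrt r$. By repetition, $Y$ reaches a fixed length in $O(\log(1/r))$ steps.

The same argument shows that every interval has an image which overlaps $\mathcal A_{w_\ast}$. By mixing, some image contains a neighbourhood of $q$. By compactness there is thus $r_1>0$ such that every interval of small length $r$ has an image containing $[q-r_1,q+r_1]$ after $O(\log(1/r))$ steps.

\medskip
\textit{Step 2: the critical orbit crosses the cycle.} Let $U$ be the interval between $w_\ast$ and $w_\ast\pm\varsigma$, for small $\varsigma$ and either sign. Write $c_k(w)=f_w^k(0)$. Lemma \ref{lem:mag}, with $\eps=0$ and $\delta=C\varsigma$, shows that $c_p(U)$ has length at least $(\log(1/\varsigma))^{-\chi-3}$. By Step 1, $f_\ast^n(c_p(U))\supset[q-r_1,q+r_1]$ for some $n=O(\log\log(1/\varsigma))$. Also $|c_{p+n}(w)-f_\ast^n(c_p(w))|\le C^n\varsigma=o(1)$ on $U$. So $c_{p+n}(w)-q(w)$ takes both signs on $U$, where $q(w)$ is the continuation of $q$.

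\medskip
\textit{Step 3: closing the critical orbit.} Preimages of $0$ are dense, by Step 1. Choose one, independently of $\varsigma$, in a linearizing neighbourhood of $q$. It has a continuation for $w$ near $w_\ast$, since the derivative up to its first arrival at $0$ is non-zero. Pull it back $m$ times along the cycle to obtain a continuous function $q_m(w)$. Then $q_m\to q$ uniformly on $U$. For large $m$, the intermediate value theorem gives $w\in U$ with $c_{p+n}(w)=q_m(w)$.

For this parameter the critical point is periodic, so $w$ is regular and $w\ne w_\ast$. As $m\to\infty$, the critical cycle spends a proportion of its time tending to one in any neighbourhood of the cycle of $q(w)$. Its drift therefore has the same sign as that of the given cycle, for small $\varsigma$ and large $m$. This proves (ii). The final assertion follows from (i), its mirror image, and (ii). \qed

\subsubsection{Proof of Theorem \ref{thm:C}}

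The only ingredient which is particular to the quadratic family is the following.

\begin{lemma}\label{lem:closing}
Let $f_w(x)=w-x^2$ and $w\in\inter J$. If $g_-(w)<0$, then $w\in\overline{\mathcal R^-}$. Likewise, if $g_+(w)>0$, then $w\in\overline{\mathcal R^+}$.
\end{lemma}

\begin{proof}
We use standard consequences of kneading theory and rigidity \cite{dMvS,GS,Lyu1}. Regular parameters are dense. Each renormalization window is mapped homeomorphically onto $[-\frac14,2]$ by straightening. Topological entropy is continuous and monotone in the parameter, and its plateaus above $\frac12\log2$ are exactly the maximal windows. It suffices to prove the first assertion.

Suppose that $f_w$ is infinitely renormalizable, or has a cycle which attracts from both sides. Then there are trapping sets which shrink to a uniquely ergodic set, so $g_+(w)=g_-(w)<0$. By upper semicontinuity of $g_+$, all nearby regular parameters are in $\mathcal R^-$.

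Otherwise, take the deepest renormalization window which contains $w$ in its interior, allowing the whole family as the window of period one. Let $a$ be the straightened parameter. Then $f_a$ has entropy at least $\frac12\log2$, and either $f_a$ is not renormalizable or $a$ is an endpoint of a maximal window. Let $Y$ be the orbit of the core of the chosen renormalization. It has a trapping neighbourhood which carries no other invariant measures. So some ergodic measure on $Y$ has negative drift.

We claim that a repelling cycle in $Y$ has negative drift. If $f_a$ is not renormalizable, it is mixing on its core. If $a$ is an endpoint, each ergodic measure lives either on the infinite transitive basic set outside the small restrictive intervals, or on those intervals when their return map is conjugate to $f_2$. On each of these sets periodic measures are dense, by the specification property \cite{Blokh}. At most one cycle is not repelling, and its measure is a limit of other periodic measures. This proves the claim.

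Entropy is not constant near $a$. Tent maps with a strictly preperiodic turning point have dense slopes in $(\sqrt2,2)$. Hence $a$ is a limit of non-renormalizable parameters whose critical point is strictly preperiodic. The corresponding parameters $w'\to w$ satisfy \eqref{eq:CE}, and hence \eqref{eq:trans} by \cite{Levin}. They are thus stochastic, and $\mathcal A_{w'}$ is the orbit of the core of the same renormalization. The repelling cycle found above continues to an interior cycle of $\mathcal A_{w'}$ with negative drift. By Theorem \ref{thm:B}(ii), $w'\in\overline{\mathcal R^-}$, and so $w\in\overline{\mathcal R^-}$.
\end{proof}

Adding a constant to $g$ adds it to $g_\pm$. Hence, almost surely, $\inf_{J'}g_-\ne0$ and $\sup_{J'}g_+\ne0$ for every rational interval $J'$. By Lemma \ref{lem:closing}, $g_-\ge0$ on the open set $\mathcal P^+$, and therefore $g_->0$ there. Similarly $g_+<0$ on $\mathcal P^-$. The two sets are disjoint, because regular parameters are dense and $g_-=g_+$ at each of them.

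Let $w_0\notin\mathcal P^+\cup\mathcal P^-$. Apart from countably many such points, both $\mathcal R^+$ and $\mathcal R^-$ accumulate at $w_0$ from both sides. The assertion then follows from Theorem \ref{thm:B}(i) and its mirror image.

By symmetry it remains to treat $w_0\in\mathcal P^+$. Let $w^+$ be the right endpoint of its component. Theorem \ref{thm:A} gives convergence up to the passage of any level $y<w^+$. This completes the proof if $w^+\in\partial J$. Suppose that $w^+\in\inter J$, and let $\eta>0$ be small. We must show that the orbit subsequently stays within $\eta$ of $w^+$ up to time $N_\eps$.

There are points of $\mathcal R^-$ in $(w^+,w^++\eta)$, so Theorem \ref{thm:B}(i) gives the upper bound. For the lower bound, choose $y\in\mathcal D\cap(w^+-\eta,w^+)$. Then $y\in\mathcal R^+$. Choose a positive box $X\times J'$ with $X\subset V$ and $y\in\inter J'$, and then an interval $B\subset\inter J'\cap(w^+-\eta,w^+)$ about $y$ as in Proposition \ref{prop:barrier}. Apply Theorem \ref{thm:A} to a test function supported in the part of the box to the left of $B$. Outside a thin set of $\eps$, the orbit enters the box before it reaches $B$. It then stays in the box until it has passed $B$. The mirror image of Proposition \ref{prop:barrier}, with $\tau$ the first passage time to the right of $B$, shows that it does not return across $B$ before time $N_\eps$. \qed

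\section{Applications}\label{sec:apps}

\subsection{Chaotic bursting in the Chialvo map}

With the parameter values used for chaotic bursting in \cite[Section 5.1]{JK1}, the Chialvo map is \eqref{eq:map} with
\[
f(v,w)=v^2e^{w-v}+0.02,\qquad G_0(v,w)=(0,\ 3.5-5v-w).
\]
Here the fast variable is the voltage $v$, and the critical point is $v=2$. The active phase begins near the lower fold at $w\approx2.566$, and the fixed point of the layer map has a flip at $w\approx1.899$. We take
\[
J=[1.8,2.55],\qquad I_w=[0.5,\ 4e^{w-2}+0.1].
\]

We first check Assumption \ref{ass:1}. The maximum of $f_w$ is $4e^{w-2}+0.02$. Its value at the left endpoint exceeds $0.9$. Its value at the right endpoint decreases with $w$, and exceeds $0.57$ at $w=2.55$. So $f_w(I_w)\subset\inter I_w$. The Schwarzian derivative is negative, as noted in \cite{Trujillo}, because $(f_w''/f_w')'=-v^{-2}-(v-2)^{-2}<0$. Since $f_w(v)>v$ on $[0.5,2]$, all orbits enter the invariant interval $[\min(2,f_w^2(2)),f_w(2)]$. Its endpoints lie on the critical orbit, so Singer's theorem gives the remaining condition.

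For $w\in J$ there is a repelling fixed point below $0.5$. Together with its other preimage it bounds an invariant interval containing $I_w$. An analytic change of coordinates makes the restrictions to these intervals an analytic family of even quasiquadratic maps. The parameter $w=1.8$ is regular. Hence Assumption \ref{ass:2} holds by \cite{AM2}.

Finally $3.5-5v-w\le-0.8$ on $\mathcal U$. The mirror image of Theorem \ref{thm:A} therefore gives the following.

\begin{proposition}
For almost every smooth $G$ with $\sup_{\mathcal U}|G-G_0|<\frac12$, and almost every $z_0\in\mathcal U$, the slow variable of the perturbed Chialvo map follows \eqref{eq:avg} from $w_0$ down to any level $y\in(1.8,w_0)$. If $n_y$ is the number of iterates needed to pass this level, then
\[
\eps n_y-\int_y^{w_0}\frac{dw}{|\bar g(w)|}\to0\quad\text{essentially},
\]
and the voltage is distributed according to $\mu_w$ in the sense of \eqref{eq:A}.
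\end{proposition}

This covers the passage through the chaotic range, its windows, and the period-doubling cascade. The perturbation $G-G_0$ may be arbitrarily small in $C^\infty$.

\subsection{Failure of averaging for the quadratic family}

Let $f_w(x)=w-x^2$, and consider the open set of fields with $|g(x,w)-(x-\frac34)|<\frac1{10}$ on $\mathcal U$. For $w\ge1.6$, the positive fixed point exceeds $0.86$, and the cycle of period two has mean $\frac12$. Their drifts are therefore positive and negative, respectively. If $w$ is stochastic and not renormalizable, both are interior cycles of $\mathcal A_w$. Such parameters have positive measure in $[1.6,2)$, by \cite{Jak,BC} and Assumption \ref{ass:2}.

By Theorem \ref{thm:B}, for almost every field in this open set, almost every orbit which starts at such a parameter $w_0\in\inter J$ is pinned. On the other hand, $\bar g(w_0)\ne0$ for almost every pair $(G,w_0)$, as one sees by varying $\omega_0$. The limiting motion is then not a solution of \eqref{eq:avg}. The averaging principle thus fails on a set of initial conditions of positive measure, for almost every field in an open set, although $\mu_w$ exists and is unique for almost every $w$.

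\section{Outlook}\label{sec:outlook}

For typical smooth fields, the reduced problem in the chaotic regime is the averaged equation, together with a stopping rule determined by the periodic windows. We have proved both parts for general unimodal families, and shown that they exhaust the possibilities for the quadratic family. The complete description extends to any family for which Lemma \ref{lem:closing} holds.

Several questions remain. The first concerns prescribed analytic fields, including the unperturbed Chialvo map. Delay can then change the limit, and our method, which uses independent fluctuations of the field on all scales, does not apply. The second concerns the duration of pinning. The bound $N_\eps$ comes from counting excursions, and we expect the true time to be much longer. The third concerns several slow variables. There the windows are bounded by hypersurfaces, and the pinning mechanism suggests that the slow motion may be confined to a topological conjugacy class of the layer maps.

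\end{document}
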